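\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{problem}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\com}{com}

\begin{document}

\title{Autonomous Hamiltonian flows and\\ the spectral norm of commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
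We prove that on every closed monotone or symplectically aspherical manifold, the spectral norm of a commutator is at most a universal constant times the supremum of Hofer's distance to the set of autonomous diffeomorphisms. Thus the Polterovich--Shelukhin conjecture, which says that this supremum is infinite, can fail only if the Hamiltonian group is commutative up to a bounded spectral error. It follows that every closed symplectically aspherical manifold satisfies the conjecture or carries a Hofer-Lipschitz Calabi quasi-morphism. We also verify the conjecture for manifolds containing suitable chains of three Lagrangians. The proof localizes filtered Floer homology along the level sets of commuting functions on the sixth power of the manifold.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The known Hamiltonian diffeomorphisms lying far from all autonomous ones were found manifold by manifold, usually by an analysis of the orbits of an explicit map. This paper gives a general reason for their existence: non-commutativity of the Hamiltonian group, as measured by spectral invariants. The result is an inequality whose proof involves no example and no count of periodic orbits.

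\subsection{Distance to autonomous diffeomorphisms and commutators}

Let $(M,\omega)$ be a closed connected symplectic manifold and let $d$ be Hofer's metric on $\Ham=\Ham(M,\omega)$. Write $\Aut\subset\Ham$ for the set of time-one maps of time-independent Hamiltonians, and put
\[
\aut(M)=\sup_{\phi\in\Ham}d(\phi,\Aut).
\]

\begin{conj}[Polterovich--Shelukhin \cite{PS}]\label{conj}
One has $\aut(M)=+\infty$ for every closed symplectic manifold.
\end{conj}

We call $M$ \emph{monotone} if $[\omega]=\kappa\, c_1$ on $\pi_2(M)$ for some $\kappa\geq0$. This includes the \emph{symplectically aspherical} manifolds, for which both classes vanish on $\pi_2(M)$. All homology groups have coefficients in $\Z_2$.

For $\phi$ in the universal cover $\widetilde{\Ham}$, let $c(\phi)$ be the spectral invariant of the fundamental class, computed from a mean-normalized Hamiltonian \cite{Sch,Oh}. The function $c$ is subadditive, vanishes at the identity, and is $1$-Lipschitz for Hofer's pseudo-metric. The \emph{spectral norm} is $\gamma(\phi)=c(\phi)+c(\phi^{-1})$. Since $\pi_1(\Ham)$ is central, a commutator $[\phi,\psi]=\phi\psi\phi^{-1}\psi^{-1}$ has a canonical lift to $\widetilde\Ham$. We always use this lift, and put
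\[
\com(M)=\sup_{\phi,\psi\in\Ham}c([\phi,\psi]).
\]

\begin{thm}\label{thm-main}
For every closed monotone symplectic manifold,
\[
\com(M)\leq 400\,\aut(M).
\]
In particular $\gamma([\phi,\psi])\leq 800\,\aut(M)$ for all $\phi,\psi\in\Ham$, and Conjecture \ref{conj} holds whenever the spectral norm is unbounded on commutators.
\end{thm}

The constants are not optimized. Theorem \ref{thm-main} does not settle Conjecture \ref{conj} in general. For instance, $\gamma$ is bounded on $\C P^n$ \cite{EP}, so there it gives only a finite lower bound. What it does, on every monotone manifold, is to impose a strong algebraic constraint on a possible counterexample.

\subsection{Calabi quasi-morphisms}

A homogeneous quasi-morphism $\mu:\Ham\to\R$ is called \emph{Calabi} \cite{EP} if
\[
\mu(\phi_H)=-\frac{\int_0^1\int_M H_t\,\omega^n\,dt}{\int_M\omega^n}
\]
for every Hamiltonian $H$ compactly supported in a displaceable open set. The construction of \cite{EP} uses a field summand in quantum homology, and aspherical manifolds have no such summand. Nevertheless the following alternative holds.

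\begin{thm}\label{thm-qm}
For every closed symplectically aspherical manifold, at least one of the following is true:
\begin{itemize}
\item[(i)] $\aut(M)=+\infty$;
\item[(ii)] $\Ham$ carries a Calabi quasi-morphism which is $1$-Lipschitz in Hofer's metric.
\end{itemize}
\end{thm}

\subsection{Chains of Lagrangian submanifolds}

Commutators of large spectral norm are easy to detect. We show in Proposition \ref{prop-lag} that in the aspherical case $2\com(M)$ bounds the lengths of the bars in the Floer homology of a pair $(\phi L,L')$, as soon as $L$ and $L'$ are disjoint. Here is an application.

Say that a closed connected manifold has an \emph{index gap} if it admits a Riemannian metric, two distinct non-conjugate points, and a homotopy class of paths joining them which contains exactly one geodesic of Morse index $0$ and none of index $1$. Spheres of dimension at least three and manifolds of non-positive curvature have an index gap.

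\begin{thm}\label{thm-chain}
Let $M$ be closed and symplectically aspherical, and let $L_1,L_2,L_3\subset M$ be closed connected Lagrangian submanifolds such that
\begin{itemize}
\item $L_1\cap L_3=\emptyset$, and $L_2$ meets each of $L_1,L_3$ transversely in one point;
\item $\pi_1(L_1\cup L_2\cup L_3)\to\pi_1(M)$ is injective;
\item $L_2$ has an index gap.
\end{itemize}
Then $\aut(M\times N)=+\infty$ for every closed monotone manifold $N$, including the point.
\end{thm}

For a chain of three curves on a surface of genus at least two, this recovers the theorem of \cite{PS} on autonomous diffeomorphisms. It also gives examples of a different kind.

\begin{cor}\label{cor-hyp}
Let $Y$ be a smooth projective variety of complex dimension at least four, with a K\"ahler form representing the class of an ample line bundle $\mathcal L$. Suppose that $Y$ is symplectically aspherical. Then Conjecture \ref{conj} holds for the smooth divisors in $|\mathcal L^k|$, for all large $k$.
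\end{cor}

One can take for $Y$ a compact quotient of an irreducible bounded symmetric domain of rank at least two and dimension at least four. The divisors then have Kazhdan fundamental groups, and in particular $b_1=0$.

\subsection{Earlier work}

Conjecture \ref{conj} was proved in \cite{PS} for products of a surface of genus at least four with an aspherical manifold. More general second factors were treated in \cite{Z,PSS}. Chor \cite{Ch} dealt with genera two and three, and Khanevsky \cite{Kh2} with the torus. Wang \cite{W} obtained higher-dimensional examples from plumbings of Lagrangian tori. The case of $S^2$ was recently settled in \cite{PS2} by means of symmetric products and braids.

The question whether commutators can have arbitrarily large \emph{Hofer} norm is due to McDuff and Polterovich; see \cite{Kh1,PS2}. In \cite{PS2} a positive answer for $S^2$ is shown to imply $\aut(S^2)=+\infty$, by an argument with equators that is particular to the sphere. Theorem \ref{thm-main} is an implication of this type in every dimension, with the spectral norm in the hypothesis.

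Our proof rests on two known tools: the loop rotation operator of \cite{PS}, and Varolgunes's Mayer--Vietoris property for commuting Hamiltonians \cite{V}, whose proof we adapt. We also use the standard device of viewing a composition of maps of $M$ as one map of a power of $M$. The passage from bounded commutators to quasi-morphisms is in the spirit of Bavard duality \cite{B}. The examples use the method of Usher \cite{U1,U2}; for chains of three spheres compare Dawid \cite{D}.

\subsection{A constraint coming from loop rotation}

Let $f,g$ be generated by time-independent functions $F,G$. A closed orbit of a word of length six, alternating between the two flows, determines six numbers $(x_1,y_1,x_2,y_2,x_3,y_3)$. They are the values of $F$ and $G$ on its successive arcs. If the word is a cube, then rotation of loops by one third permutes the three pairs $(x_j,y_j)$ cyclically.

Suppose that $\aut(M)<\infty$. By \cite{PS}, this rotation acts trivially on the filtered Floer homology of \emph{every} cube, up to a bounded shift of the filtration. It also moves each point outside the diagonal
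\[
\Delta=\{x_1=x_2=x_3,\ y_1=y_2=y_3\}.
\]
We deduce that the part of Floer homology lying over such a point has only short bars. The important step is that this conclusion does not depend on the word, and in particular holds for words which are not cubes. So, up to a bounded error, only the restriction of the Hamiltonian to $\Delta$ matters. A commutator corresponds to the function $x_1+y_1-x_2-y_2$, which vanishes on $\Delta$.

\medskip\noindent
{\sc Organization of the paper:} Section \ref{sec-floer} sets up Floer homology on $M^6$. Section \ref{sec-two} establishes its rotation and Mayer--Vietoris properties. Theorem \ref{thm-main} is proved in Section \ref{sec-loc}, Theorem \ref{thm-qm} in Section \ref{sec-qm}, and Theorem \ref{thm-chain} and Corollary \ref{cor-hyp} in Section \ref{sec-lag}. Section \ref{sec-disc} discusses what remains open.

\section{Floer homology on the sixth power}\label{sec-floer}

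In Sections \ref{sec-floer}--\ref{sec-loc} the manifold $M$ is closed and monotone. Our conventions are $\iota_{X_H}\omega=-dH$ and $\mathcal A_H=\int H\,dt-\int\omega$. The Floer differential decreases the action, and so do the continuation maps of decreasing homotopies.

\subsection{Twisted loops}

Put $X=M^6$ with the product form, and let $\sigma(z_1,\dots,z_6)=(z_2,\dots,z_6,z_1)$. A \emph{twisted loop} is a path $z:\R\to X$ with $z(t+1)=\sigma z(t)$. It is determined by its first component, which is a $6$-periodic loop in $M$. We consider only the twisted loops for which this loop is contractible. A capping is a disc in $M$ bounded by it, taken up to spheres on which $\omega$ and $c_1$ vanish.

A \emph{twisted Hamiltonian} is a smooth function $\bH:\R\times X\to\R$ with $\bH_{t+1}\circ\sigma=\bH_t$. Its action functional is
\[
\mathcal A_{\bH}=\int_0^1\bH_t(z(t))\,dt-\int_{\text{capping}}\omega .
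\]
A \emph{datum} $p=(\bH,J)$ consists of a non-degenerate twisted Hamiltonian and a regular family of compatible almost complex structures with the same twisted periodicity. It defines a Floer complex $CF(p)$. This is the fixed point Floer complex \cite{DS} of a Hamiltonian deformation of $\sigma^{-1}$. Monotonicity gives the usual compactness and transversality, also in families. The complex is finite-dimensional in each degree, and its action spectrum is discrete. Let $CF^{<a}(p)$ be the subcomplex generated by the capped orbits of action less than $a$.

A $6$-periodic Hamiltonian $H$ on $M$ defines the \emph{split} twisted Hamiltonian
\[
\bH_t(z)=\sum_{j=1}^6H_{t+j-1}(z_j).
\]
For split almost complex structures, the Floer equation of $\bH$ is that of $H$ on the cylinder $\R\times\R/6\Z$. The filtered complexes and continuation maps on $X$ and on $M$ are thus identified. In particular, the total Floer homology of any datum is the quantum homology of $M$.

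The symplectomorphism $R=\sigma^2$ has order three and commutes with $\sigma$. It acts on data by push-forward, and gives filtered isomorphisms $CF(p)\to CF(Rp)$. On twisted loops it acts as the rotation of the first component by one third of the period.

\subsection{A functorial model}

It is convenient to have a model in which continuation maps are inclusions. We use the standard homotopy colimit construction; compare \cite{V,AGV}.

Discard the data fixed by $R$, so that $R$ acts freely on the remaining ones. Order them by strict pointwise inequality of their Hamiltonians. For each chain $p_0>\dots>p_n$ with $n\ge1$, choose a regular $(n-1)$-parameter family of decreasing homotopies from $p_0$ to $p_n$, compatible on its faces with the choices for shorter chains. This is done by induction on $n$. Since $R$ acts freely, the choices can be made $R$-equivariant. Counting rigid solutions gives maps
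\[
\Psi_{p_0\dots p_n}:CF^{<0}(p_0)\to CF^{<0}(p_n)
\]
of degree $n-1$. Let $\Psi_{p_0}$ be the Floer differential. The space
\[
\cC=\bigoplus_{n\geq0}\ \bigoplus_{p_0>\dots>p_n}CF^{<0}(p_0)[n]
\]
is a complex, with differential
\[
(\xi;p_0\dots p_n)\longmapsto\sum_{i=0}^n(\Psi_{p_0\dots p_i}\xi;\,p_i\dots p_n)+\sum_{i=1}^n(\xi;\,p_0\dots\widehat{p_i}\dots p_n).
\]
The map $R$ acts on $\cC$ as an automorphism of order three.

Let $\bU$ be a bounded upper semicontinuous function on $\R\times X$ with $\bU_{t+1}\circ\sigma=\bU_t$. Denote by $\cC(\bU)\subset\cC$ the subcomplex spanned by the chains all of whose Hamiltonians are strictly greater than $\bU$. These subcomplexes have the following properties.

\begin{itemize}
\item[(C1)] If $\bU\geq\bU'$, then $\cC(\bU)\subset\cC(\bU')$. If $\bU_n$ decreases pointwise to $\bU$, then $\cC(\bU)=\bigcup_n\cC(\bU_n)$.
\item[(C2)] The homology of $\cC(\bU)$ is the direct limit of the groups $HF^{<0}(\bH)$ over $\bH>\bU$, with respect to continuation maps. If $\bU$ is smooth and non-degenerate, and $0$ is not in its action spectrum, this limit is $HF^{<0}(\bU)$.
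\item[(C3)] One has $R\,\cC(\bU)=\cC(\bU\circ R^{-1})$.
\end{itemize}

For the second part of (C1), let $\bH>\bU$. The open sets $\{\bH>\bU_n\}$ increase and cover the compact set $[0,1]\times X$, so one of them is everything. Property (C2) holds because the data above $\bU$ form a directed set, over which the homotopy colimit computes the direct limit. Likewise, $H(\cC)$ is the quantum homology of $M$.

\subsection{Profiles}

Fix $F,G\in C^\infty(M)$, and define
\[
\Phi:X\to\R^6,\qquad \Phi(z)=\big(F(z_1),G(z_2),F(z_3),G(z_4),F(z_5),G(z_6)\big).
\]
The components of $\Phi$ Poisson commute. Choose a cube $B=[-A,A]^6$ containing $\Phi(X)$, with coordinates $(x_1,y_1,x_2,y_2,x_3,y_3)$. We let $R$ act on $B$ by the cyclic permutation of the pairs $(x_j,y_j)$ which makes $\Phi$ equivariant. Its fixed point set is the diagonal $\Delta$.

A \emph{profile} is a bounded upper semicontinuous function $h:B\to\R$. Fix a smooth function $\rho\geq0$ with integral $1$ and compact support in $(0,1)$. Put
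\[
\bU_h(t,z)=\rho(t)\,h(\Phi(z))\qquad(0\leq t\leq1),
\]
extend by twisted periodicity, and write $\cC(h)=\cC(\bU_h)$. Subtracting a constant $a$ from $h$ lowers all actions by $a$. So the groups $H(\cC(h-a))$, $a\in\R$, form the filtered Floer homology of $\bU_h$. Set
\[
c(h)=\inf\big\{a:\ [M]\text{ lies in the image of }H(\cC(h-a))\to H(\cC)\big\}.
\]

Suppose that $h=\sum_j(u_j(x_j)+v_j(y_j))$ with smooth $u_j,v_j$. Then $\bU_h$ is split. It corresponds to the concatenation of the flows of $u_1\circ F$, $v_1\circ G,\dots,v_3\circ G$, and $c(h)$ is the usual spectral invariant of this Hamiltonian on $M$. In particular,
\begin{equation}\label{eq-comm}
c(0)=0,\qquad c(x_1+y_1-x_2-y_2)=c([g^{-1},f^{-1}]),
\end{equation}
where $f,g$ are the time-one maps of $F,G$. No normalization is needed in the second formula, since the means cancel.

\section{Loop rotation and the Mayer--Vietoris property}\label{sec-two}

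From now until the end of Section \ref{sec-loc}, assume that $\aut(M)<\infty$ and fix a number $w>3\aut(M)$.

We use the following result of \cite[Proposition 4.2 and Sections 8.1--8.2]{PS}. Let $T$ be the operator induced on the filtered Floer homology of $\phi^3$ by rotation of loops through one third. Then the composition
\begin{equation}\label{eq-PS}
HF^{<a}(\phi^3)\xrightarrow{\ 1+T\ }HF^{<a}(\phi^3)\longrightarrow HF^{<a+b}(\phi^3)
\end{equation}
vanishes for every $a$, provided that $b>3\,d(\phi,\Aut)$. The reason is that the second arrow factors, compatibly with $T$, through the filtered Floer homology of the cube of an autonomous map, where $T=1$.

Call a profile \emph{symmetric} if it has the form $\sum_{j=1}^3(u(x_j)+v(y_j))$, where $u,v$ are bounded and upper semicontinuous.

\begin{lma}\label{lma-rot}
If $h$ is symmetric, then $1+R$, followed by the inclusion $\cC(h)\subset\cC(h-w)$, induces zero on homology.
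\end{lma}

\begin{proof}
Approximate $u$ and $v$ from above by smooth functions, and add to the resulting Hamiltonian on $M$ a small generic positive $2$-periodic function. This gives split non-degenerate Hamiltonians $\bH>\bU_h$ which come from $2$-periodic Hamiltonians on $M$ and are cofinal in (C2). Each of them generates a cube $\phi^3$, and $R$ acts on its filtered Floer homology as $T$. Apply \eqref{eq-PS} with $b=w$ and pass to the limit.
\end{proof}

Write $h\vee h'$ and $h\wedge h'$ for the maximum and the minimum of two profiles. The next statement is a version of the Mayer--Vietoris property of \cite{V}. It does not use the assumption on $\aut(M)$.

\begin{prop}\label{prop-MV}
For any profiles $h,h'$, the square of inclusions
\[
\begin{array}{ccc}
\cC(h\vee h')&\longrightarrow&\cC(h)\\
\downarrow&&\downarrow\\
\cC(h')&\longrightarrow&\cC(h\wedge h')
\end{array}
\]
has acyclic total complex.
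\end{prop}

\begin{proof}
{\sc Step 1: approximation.} Choose smooth functions $h_n,h_n'$ which strictly decrease to $h,h'$. For $\eps>0$ take a smooth function $\chi$ which vanishes on $(-\infty,\eps]$, is positive on $(\eps,\infty)$, and satisfies $|\chi(s)-\max(s,0)|\leq2\eps$. Put
\[
\alpha=\chi(h_n-h_n'),\qquad\beta=\chi(h_n'-h_n),
\]
and let $u$ be a smooth function within $\eps$ of $h_n\wedge h'_n$. The functions $\alpha,\beta$ are non-negative, have disjoint supports, and vanish to infinite order at each of their zeros. Moreover
\begin{equation}\label{eq-four}
u+\alpha+\beta,\qquad u+\alpha,\qquad u+\beta,\qquad u
\end{equation}
are within $3\eps$ of $h_n\vee h_n'$, $h_n$, $h_n'$, $h_n\wedge h_n'$ respectively.

Let $\bK$ be the sum of the constant $2^{-n}$ and a much smaller function which vanishes for $t$ in an interval containing the support of $\rho$. For a generic choice, the four Hamiltonians $\bK+\bU_k$, with $k$ as in \eqref{eq-four}, are non-degenerate and do not have $0$ in their spectra. If $\eps=\eps_n$ tends to zero fast enough, they form four decreasing sequences. The limits are the functions defining the corners of our square.

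Acyclicity passes to increasing unions. By (C1) and (C2), it therefore suffices to prove acyclicity for the square of the complexes $CF^{<0}(\bK+\bU_k)$. Its edges are continuation maps and its diagonal is a chain homotopy. Up to isomorphism, the total complex does not depend on the monotone homotopies used, so we take convex interpolations.

{\sc Step 2: the part preserving the action.} The action drop along a solution equals its energy plus the integral of $-\partial_s\bH\geq0$. If the drop is zero, the solution is constant in $s$, and the Hamiltonians at its two ends agree along it. By the flatness of $\alpha$ and $\beta$, they then agree to infinite order. Hence the solution is regular, and it joins two copies of the same capped orbit. For degree reasons, such solutions contribute only to the edges of the square.

We perturb the homotopies slightly to achieve transversality. The spectra are discrete, so the resulting maps still do not increase the action. By Gromov compactness and the regularity just noted, their action-preserving part counts exactly these constant solutions.

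{\sc Step 3: cancellation.} Filter the total complex by action. Along an orbit of any of the four Hamiltonians, $\Phi$ is constant for $t$ in the support of $\rho$, because its components commute. Let $q\in B$ be this constant value.

If $\alpha(q)>0$, then $\beta$ vanishes near $q$. The orbit is then shared by the two ends of an edge in the $\beta$-direction, and this edge maps one copy to the other. No action-preserving map in the $\alpha$-direction involves it. The case $\beta(q)>0$ is symmetric. If $\alpha(q)=\beta(q)=0$, the orbit occurs at all four corners, and all four edges are the identity on it.

So the associated graded complex is a direct sum of acyclic complexes. The filtration is finite in each degree, and the proposition follows.
\end{proof}

\section{Localization to the diagonal and the proof of the main theorem}\label{sec-loc}

\subsection{Relative persistence modules}

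For profiles $h\geq h'$, define a persistence module $Q(h,h')$ by
\[
Q(h,h')_a=H\big(\cC(h'-a)/\cC(h-a)\big),\qquad a\in\R,
\]
with structure maps induced by inclusions. It need not be of finite type. We call it \emph{$b$-small} if the structure map from $a$ to $a+b$ vanishes for every $a$. If $h_1\geq h_2$ and $h_1'\geq h_2'$, there is a natural morphism $Q(h_1,h_1')\to Q(h_2,h_2')$. We record three consequences of Proposition \ref{prop-MV} and (C1).

\medskip\noindent
{\bf Excision.} Suppose that at each point of $B$, either $(h_1,h_1')=(h_2,h_2')$, or else $h_1=h_1'$ and $h_2=h_2'$. Then $Q(h_1,h_1')\to Q(h_2,h_2')$ is an isomorphism. Indeed, $h_1'\vee h_2=h_1$ and $h_1'\wedge h_2=h_2'$.

\medskip
For continuous $h\geq h'$ and a closed set $E\subset B$, put
\[
Q_E=Q\big(h'+(h-h')\one_E,\ h'\big).
\]
There are restriction morphisms $Q_E\to Q_{E'}$ for $E'\subset E$.

\medskip\noindent
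{\bf Gluing.} For closed sets $E,E'$ there is a long exact sequence of persistence modules
\[
\dots\to Q_{E\cap E'}\xrightarrow{\ \delta\ }Q_{E\cup E'}\to Q_E\oplus Q_{E'}\to Q_{E\cap E'}\to\cdots
\]
In particular $Q_{E\cup E'}=Q_E\oplus Q_{E'}$ if $E$ and $E'$ are disjoint.

\medskip\noindent
{\bf Continuity.} If closed sets $E_n$ decrease to $E$, then $Q_E=\varinjlim Q_{E_n}$.

\subsection{Points outside the diagonal}

\begin{lma}\label{lma-stalk}
Let $h\geq h'$ be continuous, and let $q\in B\setminus\Delta$. Then $Q_{\{q\}}$ is $2w$-small.
\end{lma}

\begin{proof}
Put $\ell=h(q)-h'(q)$. Let $e$ be the profile equal to $h'(q)$ at $q$ and to $\min h'$ elsewhere. It lies below both $h'$ and the constant $h'(q)$. Applying excision twice gives
\[
Q_{\{q\}}\cong Q(e+\ell\one_{q},e)\cong Q\big(h'(q)+\ell\one_q,\ h'(q)\big).
\]
Up to a translation of the parameter $a$, the last module is $Q(\ell\one_q,0)$. It remains to show that this module is $2w$-small.

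Let $I$ be the set of the three $x$-coordinates of $q$, and $J$ the set of its three $y$-coordinates. The finite set $P=(I\times J)^3$ is $R$-invariant and contains $q$. Consider the symmetric profile
\[
S=\ell\sum_{j=1}^3\big(\one_I(x_j)+\one_J(y_j)-2\big).
\]
It vanishes on $P$ and is at most $-\ell$ elsewhere. We therefore have $R$-equivariant morphisms
\begin{equation}\label{eq-retract}
Q(\ell\one_P,0)\longrightarrow Q(S+\ell,S)\longrightarrow Q(S+\ell\one_P,S).
\end{equation}
Their composition is an isomorphism by excision. So the first one is injective.

Let $\nu$ denote the operator $1+R$ followed by the structure map raising $a$ by $w$. The profiles $S-a$ and $S+\ell-a$ are symmetric. By Lemma \ref{lma-rot}, $\nu$ vanishes on the two outer terms of the exact sequence
\[
H(\cC(S-a))\to Q(S+\ell,S)_a\to H(\cC(S+\ell-a)),
\]
for every $a$. Hence $\nu^2$ vanishes on $Q(S+\ell,S)$, and by \eqref{eq-retract} also on $Q(\ell\one_P,0)$.

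Over $\Z_2$, the operator $\nu^2$ is $1+R^2$ followed by the structure map raising $a$ by $2w$. By gluing,
\[
Q(\ell\one_P,0)=\bigoplus_{q'\in P}Q(\ell\one_{q'},0),
\]
and $R$ permutes the summands as it permutes the points of $P$. Since $q\notin\Delta$, we have $R^2q\neq q$. So for $\xi$ in the summand of $q$, the $q$-component of $\nu^2\xi$ is the image of $\xi$ under the structure map. This image must vanish.
\end{proof}

\subsection{From points to the whole cube}

We now use the usual dimension argument of sheaf theory. Its point is that the errors at different points do not accumulate.

\begin{prop}\label{prop-loc}
Let $h\geq h'$ be continuous profiles which agree on $\Delta$. Then $Q(h,h')$ is $128w$-small.
\end{prop}

\begin{proof}
By an \emph{$m$-slice} we mean a subset of $B$ obtained by fixing $6-m$ of the coordinates. We show by induction that $Q_E$ is $2^{m+1}w$-small for every $m$-slice $E$. The case $m=6$ is the proposition.

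For $m=0$, the module $Q_{\{q\}}$ vanishes if $q\in\Delta$, and Lemma \ref{lma-stalk} applies otherwise.

Let $m\geq1$ and put $b=2^mw$. Choose a free coordinate $s$ on $E$. For a closed set $Z\subset[-A,A]$, write $E(Z)=E\cap\{s\in Z\}$. Take $\xi\in(Q_E)_a$, and let $\xi'\in(Q_E)_{a+b}$ be its image. By the induction hypothesis, $\xi'$ restricts to zero on each $(m-1)$-slice $E(\{s_0\})$. By continuity, it restricts to zero on $E(Z)$ for some closed neighborhood $Z$ of $s_0$.

By compactness, we can divide $[-A,A]$ into finitely many consecutive closed intervals $Z_i$ such that $\xi'$ restricts to zero on every $E(Z_i)$. Let $E'$ be the union of the sets $E(Z_i)$ with $i$ even, and $E''$ the union of those with $i$ odd. Both are disjoint unions, so $\xi'$ restricts to zero on $E'$ and on $E''$. By gluing, $\xi'=\delta\eta$ for some $\eta\in(Q_{E'\cap E''})_{a+b}$.

The set $E'\cap E''$ is a finite disjoint union of $(m-1)$-slices. Thus $\eta$ dies at the level $a+2b$, and so does $\xi$.
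\end{proof}

\begin{cor}\label{cor-spec}
If two continuous profiles $h_1,h_2$ agree on $\Delta$, then
\[
|c(h_1)-c(h_2)|\leq128w.
\]
\end{cor}

\begin{proof}
Put $h'=h_1\wedge h_2$. Clearly $c(h')\leq c(h_i)$. By Proposition \ref{prop-loc} and the exact sequence of a pair, the image in $H(\cC(h'-a-128w))$ of any class in $H(\cC(h'-a))$ comes from $H(\cC(h_i-a-128w))$. Hence $c(h_i)\leq c(h')+128w$ for $i=1,2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $\aut(M)<\infty$. The function $x_1+y_1-x_2-y_2$ vanishes on $\Delta$. Apply Corollary \ref{cor-spec} and \eqref{eq-comm}, and let $w$ decrease to $3\aut(M)$. As $F$ and $G$ were arbitrary, we obtain
\[
|c([f,g])|\leq384\,\aut(M)\qquad\text{for all }f,g\in\Aut .
\]

Now let $\phi,\psi\in\Ham$ and $r>\aut(M)$. Write $\phi=fe$ and $\psi=ge'$, where $f,g\in\Aut$ and $e,e'$ are the endpoints of Hamiltonian paths of Hofer length less than $r$. In $\widetilde\Ham$, the element $[\phi,\psi]$ differs from $[f,g]$ by a product of four conjugates of these paths and their inverses. Therefore
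\[
c([\phi,\psi])\leq384\,\aut(M)+4r .
\]
Letting $r$ decrease to $\aut(M)$ proves the first inequality. The bound on $\gamma$ follows, because the inverse of a commutator is a commutator.
\end{proof}

\section{Calabi quasi-morphisms}\label{sec-qm}

\begin{lma}\label{lma-HB}
Let $\Gamma$ be a group, and let $c:\Gamma\to\R$ be subadditive with $c(1)=0$. Suppose that $c\leq K$ on all commutators. Then there is a homogeneous quasi-morphism $\mu$ on $\Gamma$ with
\[
\mu(g)\leq\bar c(g):=\lim_{n\to\infty}c(g^n)/n\qquad\text{for all }g\in\Gamma.
\]
\end{lma}

\begin{proof}
Let $V$ be the real vector space with basis $\langle g\rangle$, $g\in\Gamma$, and put $\partial(a,b)=\langle a\rangle+\langle b\rangle-\langle ab\rangle$. For $v\in V$ define
\[
P(v)=\inf\Big\{\sum_it_i\,c(g_i)+2K\sum_j|s_j|\ :\ v=\sum_it_i\langle g_i\rangle+\sum_js_j\,\partial(a_j,b_j),\ t_i\geq0\Big\}.
\]
Every $v$ has such a presentation, because $-\langle g\rangle=\langle g^{-1}\rangle-\partial(g,g^{-1})-\partial(1,1)$.

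We claim that $P(0)=0$. The presentations of $0$ with given group elements and given signs of the $s_j$ form a rational polyhedral cone, on which the cost is linear. So it suffices to treat integer coefficients. Allowing repetitions, we may assume that there are $m$ coefficients $t_i=1$ and $N$ coefficients $s_j=\pm1$.

Form two lists of elements of $\Gamma$. The first begins with $g_1,\dots,g_m$. It continues, for $j=1,\dots,N$, with the two entries $a_j,b_j$ if $s_j=1$, and with the single entry $a_jb_j$ if $s_j=-1$. The second consists, for $j=1,\dots,N$, of the single entry $a_jb_j$ if $s_j=1$, and of the two entries $a_j,b_j$ if $s_j=-1$. Our relation says that the two lists are permutations of each other. They have at most $2N$ entries.

Moving one entry of a list to another position multiplies the product of the list by a commutator. The products of our two lists are $g_1\cdots g_m\Pi$ and $\Pi$, where $\Pi=\prod_j a_jb_j$. Hence $(g_1\cdots g_m)^{-1}$ is a product of at most $2N$ commutators, and
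\[
0=c(1)\leq\sum_ic(g_i)+2NK .
\]
This proves the claim.

It follows that $P$ is a finite sublinear functional. By the Hahn--Banach theorem there is a linear functional $\lambda\leq P$. The function $g\mapsto\lambda(\langle g\rangle)$ is at most $c$, and it is a quasi-morphism of defect at most $2K$. Let $\mu$ be its homogenization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-qm}]
Suppose that $\aut(M)<\infty$. In the aspherical case $c$ descends to $\Ham$ \cite{Sch}. Theorem \ref{thm-main} and Lemma \ref{lma-HB} give a homogeneous quasi-morphism $\mu$ on $\Ham$ with
\begin{equation}\label{eq-sandwich}
-\bar c(\phi^{-1})\leq\mu(\phi)\leq\bar c(\phi).
\end{equation}

Let $H$ be supported in a displaceable open set. The non-normalized spectral invariants of all iterates of $\phi_H^{\pm1}$ are then uniformly bounded \cite{EP}. So both sides of \eqref{eq-sandwich} equal minus the mean of $H$, and $\mu$ is Calabi.

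Inequality \eqref{eq-sandwich} also gives $|\mu(\phi)|\leq d(\phi,\mathrm{id})$. If $D$ is the defect of $\mu$, then
\[
n|\mu(\phi)-\mu(\psi)|\leq|\mu(\phi^n\psi^{-n})|+D\leq n\,d(\phi,\psi)+D .
\]
Dividing by $n$ and letting $n\to\infty$ shows that $\mu$ is $1$-Lipschitz.
\end{proof}

\section{Lagrangian barcodes and examples}\label{sec-lag}

In this section $M$ is symplectically aspherical.

\subsection{Disjoint Lagrangians}

Let $L,L'$ be closed connected Lagrangians such that $\omega$ vanishes on $\pi_2(M,L)$ and on $\pi_2(M,L')$. Fix a component $\eta$ of the space of paths from $L$ to $L'$, and assume that every loop in $\eta$ sweeps out zero symplectic area. For $\phi\in\widetilde\Ham$ with $\phi L$ transverse to $L'$, let $V(\phi)$ be the filtered Floer homology generated by the Hamiltonian chords in $\eta$. Its barcode is finite.

Lagrangian Floer homology is a filtered module over Hamiltonian Floer homology. Multiplication by cycles representing the fundamental class shows that $V(\phi)$ and $V(\chi\phi)$ are $b$-interleaved for every $b>\max\big(c(\chi),c(\chi^{-1})\big)$; this is the argument of \cite{KS}.

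\begin{prop}\label{prop-lag}
If $L\cap L'=\emptyset$, then every bar of every $V(\phi)$ has length at most $2\com(M)$.
\end{prop}

\begin{proof}
All bars are finite, since the total Floer homology vanishes. Choose a function $G$ equal to $1$ near $L$ and to $0$ near $L'$, and let $g^s$ be its flow.

The chords of $\phi g^s$ are those of $\phi$, preceded by a constant arc on $L$. Their actions are increased by $s$. The chords of $g^s\phi$ are those of $\phi$, followed by a constant arc on $L'$, and their actions are unchanged. Barcodes depend continuously on $s$, and their endpoints are actions of chords. Hence the barcode of $V(\phi g^s)$ is that of $V(g^s\phi)$ translated by $s$. Normalizing $G$ translates both barcodes by the same amount.

On the other hand, $\phi g^s$ and $g^s\phi$ differ by a commutator. So the two modules are $b$-interleaved for every $b>\com(M)$ and every $s$. For large $s$ the two barcodes are far apart, and this is possible only if all bars have length at most $2b$.
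\end{proof}

\subsection{Proof of Theorem \ref{thm-chain}}

We first show that $\com(M)=+\infty$. Let $p$ and $q$ be the points at which $L_2$ meets $L_1$ and $L_3$. Choose a metric on $L_2$ and a class of paths from $p$ to $q$ as in the definition of an index gap. This is possible because diffeomorphisms of $L_2$ act transitively on pairs of distinct points. Let $\eta$ be the corresponding component of the space of paths from $L_1$ to $L_3$ in $M$.

\medskip\noindent
{\sc Step 1: topology.} The group $\pi_1(L_1\cup L_2\cup L_3)$ is the free product of the groups $\pi_1(L_i)$, and it injects into $\pi_1(M)$. This has three consequences.

First, a disc with boundary on $L_i$ can be capped off inside $L_i$ to form a sphere. So $\omega$ and the Maslov class vanish on $\pi_2(M,L_i)$.

Second, a loop in $\eta$ is an annulus whose boundary circles lie on $L_1$ and on $L_3$. Conjugates of distinct free factors intersect trivially, so these circles are contractible in $L_1$ and $L_3$, and the annulus can be capped off to form a sphere. Therefore the action on $\eta$ is real-valued and the Floer complex is $\Z$-graded.

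Third, by the normal form in a free product, a path in $L_2$ from $p$ to $q$ belongs to $\eta$ only if it lies in the chosen homotopy class in $L_2$.

\medskip\noindent
{\sc Step 2: chords.} Identify a neighborhood of $L_2$ with a cotangent disc bundle of radius $\delta$, in such a way that $L_1$ and $L_3$ meet it in the fibers over $p$ and $q$. Let $r$ be the norm of a covector. Given a large number $\tau$, take a non-increasing function $k(r)$ which equals $\tau$ near $0$ and vanishes near $\delta$. In between, let it be first strictly concave, then linear, and then strictly convex. Choose the slope $-s$ of the linear part so that $s$ is not the length of a geodesic from $p$ to $q$. Extend $k(r)$ by zero to $M$, and let $\phi$ be its time-one map.

Each geodesic of length $\ell<s$ in the chosen class gives two non-degenerate chords, located where $k'=-\ell$. There is an inner chord in the concave part and an outer chord in the convex part. By Step 1 there are no other chords in $\eta$. Up to a common constant, the action of a chord is $k-rk'$. By concavity and convexity, it is at least $\tau$ for an inner chord and at most $\delta\ell$ for an outer one.

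The index computation for reparametrized geodesic flows \cite{U2} shows the following. After an overall shift of the grading, a geodesic of Morse index $i$ gives an outer chord of degree $\epsilon i$ and an inner chord of degree $\epsilon i+1$. Here $\epsilon=\pm1$ is a fixed sign, whose value will not matter.

\medskip\noindent
{\sc Step 3: a long bar.} Let $\ell_0$ be the length of the unique geodesic of index $0$. For large $\tau$ we have $s>\ell_0$. Let $y_0$ and $x_0$ be the outer and the inner chord of this geodesic. Since there is no geodesic of index $1$, these are the only generators in degrees $0$ and $1$. If $\epsilon=1$ there are no generators in negative degrees, and if $\epsilon=-1$ there are none in degrees above $1$. The complex is acyclic, so in both cases $\partial x_0=y_0$.

Thus $V(\phi)$ has a bar of length at least $\tau-\delta\ell_0$. As $\tau$ is arbitrary, Proposition \ref{prop-lag} gives $\com(M)=+\infty$.

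\medskip
Finally, let $N$ be monotone. Then $M\times N$ is monotone. The product formula for spectral invariants \cite{EP2} gives $c(\chi\times\mathrm{id}_N)=c(\chi)$. Hence $\com(M\times N)=+\infty$, and Theorem \ref{thm-main} applies. \qed

\begin{proof}[Proof of Corollary \ref{cor-hyp}]
Let $D\in|\mathcal L^k|$ be smooth, and let $n\geq3$ be its complex dimension. Both $[\omega|_D]$ and $c_1(D)=(c_1(Y)-k[\omega])|_D$ vanish on $\pi_2(D)$. So $D$ is symplectically aspherical.

For large $k$, the linear system contains a divisor with one singular point, of type $A_3$. The Milnor fiber of this singularity contains three Lagrangian spheres which intersect as in Theorem \ref{thm-chain} \cite{KhS}. After deforming the K\"ahler form within its class to be standard near the singular point, we obtain such a chain in a nearby smooth divisor. By Moser's theorem we obtain one in $D$. The union of the spheres is simply connected, and $S^n$ has an index gap. So Theorem \ref{thm-chain} applies.
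\end{proof}

\section{Discussion}\label{sec-disc}

\subsection{Aspherical manifolds}

By Theorem \ref{thm-main}, Conjecture \ref{conj} for aspherical manifolds would follow from a positive answer to the next question.

\begin{problem}
Is $\com(M)=+\infty$ for every closed symplectically aspherical manifold of positive dimension?
\end{problem}

This is at least as strong as the conjecture that the spectral norm is unbounded on such manifolds. The proof of Theorem \ref{thm-qm} shows that a manifold giving a negative answer would carry a Hofer-Lipschitz Calabi quasi-morphism.

\subsection{Other manifolds and full powers}

Monotonicity was used only for the Floer-theoretic foundations in Sections \ref{sec-floer} and \ref{sec-two}. It is natural to expect Theorem \ref{thm-main} for all closed symplectic manifolds, but we have not proved this. Manifolds with bounded spectral norm, such as $\C P^n$, lie beyond the method. For $S^2$, the proof in \cite{PS2} relies on invariants that have no known counterpart in higher dimensions.

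Our argument shows that loop rotation acts non-trivially on long bars, but it does not control their multiplicities. For this reason it gives no lower bound for the distance to the set of $k$-th powers, which is the other quantity studied in \cite{PS}.

\end{document}
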